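# Online bipartite matching with $o(\log^2 n)$ amortized replacements, and a nearly matching lower bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Servers are given in advance, $n$ clients arrive one at a time with their edges, and a maximum matching must be maintained. The best known bounds on the total number of replacements were $O(n\log^2 n)$ and $\Omega(n\log n)$, and the lower bound was conjectured to be tight. We improve both. We give a deterministic polynomial-time algorithm with $O(n\log^2 n/\log\log n)$ replacements. We also show that every deterministic algorithm needs $\Omega(n\log^2 n/(\log\log n)^2)$ replacements, even when clients have degree at most three. In particular, the conjectured $O(n\log n)$ bound for shortest augmenting paths is false.

## 1. Introduction

One side of a bipartite graph, the *servers*, is known in advance. The $n$ *clients* arrive one at a time with all their edges. After each arrival the algorithm must hold a maximum matching $M_t$. Its *recourse* is the total number of times that a client's assignment changes. This is within a factor two of $\sum_t |M_t\oplus M_{t-1}|$.

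### Previous results

Grove, Kao, Krishnan and Vitter [11] introduced the problem. They proved a lower bound of $\Omega(n\log n)$, and a matching upper bound for clients of degree at most two. Chaudhuri, Daskalakis, Kleinberg and Lin [9] proved that the shortest augmenting path algorithm (SAP) has recourse $O(n\log n)$ under random arrival order, and conjectured the same bound in the worst case. The conjecture holds on forests [7].

For general graphs, Bosek, Leniowski, Sankowski and Zych [6] obtained $O(n^{3/2})$. Bernstein, Holm and Rotenberg [4] then proved that SAP has recourse $O(n\log^2 n)$. They posed closing the gap, for any replacement strategy, as their main open problem. Buchbinder, Gupta, Hathcock, Karlin and Sarkar [8] extended the same bound to matroid intersection.

In August 2026, Baligács, Bosek, Putra, Sokołowski and Zych-Pawlewicz [2] proved an $\Omega(n\log^2 n)$ lower bound in the *malicious* model, where an adversary replaces the matching before every arrival. So no analysis that ignores which matching is maintained can improve on [4]. For the original problem, they list $\Omega(n\log n)$ and $O(n\log^2 n)$ as the best known bounds.

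### New results

**Theorem 1.** There is a deterministic polynomial-time online algorithm that maintains a maximum matching with recourse
$$O\!\left(\frac{n\log^2 n}{\log\log n}\right).$$
It does not need to know $n$, and at each arrival it augments along at most one path.

**Theorem 2.** For every deterministic online algorithm and every sufficiently large $n$, there is an instance with $n$ servers and at most $n$ clients, each of degree at most three, on which the recourse is
$$\Omega\!\left(\frac{n\log^2 n}{(\log\log n)^2}\right).$$

For deterministic algorithms, the gap between the bounds thus drops from $\log n$ to $\log\log n$. Theorem 1 separates the original problem from the malicious model. It also covers capacitated servers, by the usual reduction that copies each server [4]. Theorem 2 applies to SAP with any deterministic tie-breaking rule, so it refutes the conjecture of [9].

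The algorithm of Theorem 1 is not SAP, and we do not improve the upper bound for SAP itself. Theorem 2 does not cover randomized algorithms against an oblivious adversary.

### Ideas and credit

The analysis of [4] pays $O(n\log n)$ for each halving of the slack in Hall's condition. We pay $O(n\log n)$ for each drop by a factor $K\approx\log^{1/3}n$. Each such range of slack is handled by a separate *layer*.

Within a layer, augmenting paths follow decreasing server prices, as in auction and push–relabel algorithms [5, 10]. The price must drop at each server by at least that server's *weight*. Non-uniform weights in push–relabel were used for static maximum flow in [3]. Our weights adapt to the slack among servers of similar price. The expansion argument that bounds the prices is adapted from [4].

The lower bound combines the joining of paths from [11] with a recursion into the servers that the algorithm has chosen to occupy, in the spirit of [1].

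## 2. Surplus, rank and flats

Consider a bipartite graph with a matching that covers all clients. Write $\Gamma(c)$ for the neighbourhood of a client $c$. For a set $Y$ of servers, define
$$C(Y)=\{c:\Gamma(c)\subseteq Y\},\qquad \sigma(Y)=|Y|-|C(Y)|.$$
Let $T(Y)$ be the set of servers in $Y$ that are not matched to a client of $C(Y)$. Then $|T(Y)|=\sigma(Y)\ge 0$. The *surplus* $\sigma$ is submodular, because $|C(\cdot)|$ is supermodular.

Define the *rank* and the *marginal rank* by
$$\rho(X)=\min_{Y\supseteq X}\sigma(Y),\qquad \rho(X\mid Y)=\rho(X\cup Y)-\rho(Y).$$
The rank is monotone and submodular, and $\rho(\emptyset)=0$. In particular, $\rho(X\mid Y)$ does not increase when $Y$ grows.

Suppose that $X\subseteq X'$, that $Y$ attains $\rho(X)$, and that $Y'$ attains $\rho(X')$. Then $\sigma(Y\cap Y')\ge\sigma(Y)$, so by submodularity $Y\cup Y'$ attains $\rho(X')$. Hence there is a unique largest set $\operatorname{cl}(X)$ attaining $\rho(X)$, and the *closure* $\operatorname{cl}$ is monotone.

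Call $Y$ *exact* if $\sigma(Y)=\rho(Y)$. Call it a *flat* if every proper superset has strictly larger surplus. Every closure is a flat, and every flat is exact.

**Lemma 3.** Let $Y$ be exact.

(a) For every set $U$ of servers, $|T(Y)\cap U|\le\sigma(U)$.

(b) For every $Y'\supseteq Y$, the clients of $C(Y')\setminus C(Y)$ can be matched into $Y'\setminus Y$.

*Proof.* (a) We have $T(Y)\cap U\subseteq T(Y\cap U)$, and
$$\sigma(Y\cap U)\le\sigma(U)+\sigma(Y)-\sigma(Y\cup U)\le\sigma(U).$$

(b) For $Q\subseteq C(Y')\setminus C(Y)$, exactness gives
$$0\le\sigma(Y\cup\Gamma(Q))-\sigma(Y)\le|\Gamma(Q)\setminus Y|-|Q|.$$
Now apply Hall's theorem. ∎

## 3. Reduction to a single layer

A *layer* holds some servers, some clients, and a matching of all its clients to its servers. Inside a layer, the notions of Section 2 refer to the subgraph induced by its current vertices. A layer serves two kinds of requests.

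* **Import.** It receives new servers $E$ and new clients $Q$, with a matching of $Q$ into $E$. No client already in the layer has a neighbour in $E$. We say that the import brings $|E|-|Q|$ *holes*.
* **Insert.** It receives a client that has a neighbour in the layer, and must match it along an augmenting path within the layer. Each reassignment of another client on that path is a *move*.

After a request, a layer with *threshold* $\delta$ may perform any number of **exports**. An export chooses a set $E$ with $\sigma(E)<\delta|E|$, and removes $E$ and all clients matched into $E$.

Every insertion uses up a free server, and only imports add free servers. So in an initially empty layer, the number of insertions is at most the number of imported holes.

**Proposition 4.** Let $K\ge2$ be a power of two, let $N<2^{K^3}$, and let $1/\delta$ be a positive integer. There is a deterministic, initially empty layer with threshold $\delta$ and the following guarantee. If its imports bring at most $N$ servers and at most $K\delta N$ holes in total, then it serves all requests with $O(K^3N)$ insertions and moves. Its running time is polynomial in $N$, $K$ and $1/\delta$.

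We prove this in Section 4.

### Proof of Theorem 1

*Accept* an arriving client if it can be matched together with all previously accepted clients, and otherwise ignore it forever. The matchable sets of clients form a matroid, so every matching that covers the accepted clients is maximum.

First suppose that $n$ is known. Put $N=2n$, let $K\ge2$ be the least power of two with $K^3>\log_2N$, and put $q=\lceil\log_KN\rceil$. Then
$$K^3=O(\log n),\qquad q=O(\log n/\log\log n).$$

We use the following layers.

* Layer $0$ has threshold $1/2$ and initially holds all servers. It inserts along shortest augmenting paths, and after each insertion it exports for as long as possible.
* For $1\le k\le q$, layer $k$ is the layer of Proposition 4 with threshold $\delta_k=K^{-k}$.
* Layer $q+1$ only stores what it imports.

When layer $k$ exports $E$, layer $k+1$ imports $E$ and $C(E)$ with their current matching. This brings $\sigma(E)$ holes. The other clients that were matched into $E$ become *pending*. Exports are passed on in the order in which they occur.

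A newly accepted client is also pending. Whenever all exports have been passed on and some client is pending, we insert it into the first layer that contains one of its neighbours. An arrival is finished when no client is pending.

*All requests are legal.* By induction, a client in layer $k$ has no neighbour in an earlier layer. Hence all imports are legal.

An export from layer $0$ satisfies $|E|<2|C(E)|$, and the clients of $C(E)$ never return to layer $0$. So at most $N$ servers ever leave layer $0$. Thus layer $1$ imports at most $N=K\delta_1N$ holes. For $1\le k<q$, layer $k+1$ imports at most $\delta_kN=K\delta_{k+1}N$ holes. So Proposition 4 applies to layers $1,\dots,q$.

An export from layer $q$ has $\sigma(E)<\delta_qN\le1$, so layer $q+1$ has no holes. Its clients have all their neighbours in it. A pending client with all its neighbours in layer $q+1$ would therefore violate Hall's condition for the accepted clients. So no client is ever inserted there.

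*Cost.* Layer $0$ receives at most $n+N$ insertions, namely the arrivals and the clients made pending by its own exports. Before each insertion, $|C(Y)|\le|Y|/2$ holds for all $Y$ in layer $0$.

Let $Y_1$ be the set of its matched servers, and let $Y_{j+1}$ be the set of servers matched to $C(Y_j)$. Then $|Y_1|\le n$ and $|Y_{j+1}|\le|Y_j|/2$, so $Y_j=\emptyset$ for some $j=O(\log n)$. A server outside $Y_{j+1}$ is free, or its client has a neighbour outside $Y_j$. So there is an augmenting path of length $O(\log n)$, and layer $0$ costs $O(n\log n)$ in total.

The recourse is at most the number of insertions and moves in all layers, which is
$$O(n\log n)+q\cdot O(K^3N)=O(n\log^2n/\log\log n).$$
This also shows that every arrival finishes. The running time is polynomial, since $1/\delta_q\le KN$ and layer $0$ can find its exports by submodular minimization.

*Unknown $n$.* Double a guess for $n$ whenever it is exceeded, simulate the algorithm from the start with the new guess, and switch to its matching. A switch costs at most the current number of clients, and the costs for successive guesses sum geometrically.

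*One path per arrival.* Maintain the matching above only virtually, and call it $M'$. When a client is accepted, update $M'$. Then augment the actual matching $M$ along the path of $M\oplus M'$ that starts at the new client. This path is augmenting because $M'$ covers all accepted clients.

Each client on the path disagreed with $M'$ before the augmentation and agrees with it afterwards. Disagreements are created only by changes of $M'$. So the recourse of $M$ is at most that of $M'$. ∎

## 4. The layer: proof of Proposition 4

Put
$$R=\log_2K,\qquad \Delta=12/\delta,\qquad \Lambda=K^2\Delta .$$
Note that $\Lambda\ge48$ and $\Lambda\ge\Delta+K$.

### 4.1 The algorithm

Each server $s$ has three attributes:

* an integer *price* $p(s)\ge0$;
* a *zone* $i(s)\in\{0,\dots,K\}$, which tracks $p(s)/\Lambda$;
* a *class* $r(s)\in\{0,\dots,R\}$, which determines its *weight* $w(s)=2^{r(s)}$.

The pair $(i(s),r(s))$ is the *type* of $s$. We write $w(Z)=\sum_{s\in Z}w(s)$.

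For a client $c$, let $m(c)$ be the minimum price in $\Gamma(c)$. For a server $s$, let $m(s)=m(c)$ if $s$ is matched to $c$, and let $m(s)=0$ if $s$ is free. Define
$$\operatorname{gap}(s)=p(s)-m(s)\ge0,$$
and call $s$ *stretched* if $\operatorname{gap}(s)>w(s)$. For integers $j\ge1$, put
$$U_j=\{s:p(s)\ge j\},\qquad L_j=\{s:m(s)<j\le p(s)\}.$$

The layer also keeps server sets $F_{i,r}$ for $0\le i\le K$ and $0\le r<R$. They are initially empty. Below, "every $F$" means each of these sets.

**Import.** Give the new servers price $0$, zone $0$ and class $R$. Replace every $F$ by its closure, and stabilize.

**Insert $c$.** Let $s_1$ be a cheapest neighbour of $c$. While $s_t$ is matched, let $s_{t+1}$ be a cheapest neighbour of its client. Augment along the resulting path. Replace every $F$ by its closure, and stabilize.

**Stabilize.** Repeatedly apply the first applicable rule in the following list, until none applies.

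1. **Export.** If some $E$ has $\sigma(E)<\delta|E|$, replace every $F$ by $\operatorname{cl}(F\cup E)$. Then export $E$ and delete it from every $F$.
2. **Demote.** Suppose that a set $X$ of servers of one type $(i,r)$, with $r\ge1$, satisfies
$$\rho(X\mid F_{i,r-1})<\delta\,2^r|X|.$$
Give its servers class $r-1$. Replace $F_{i',r'}$ by $\operatorname{cl}(F_{i',r'}\cup X)$ for all indices with $r'\ge r-1+|i-i'|$.
3. **Lower.** If more than half of the servers of some $L_j$ are stretched, decrease every price in $U_j$ by one.
4. **Raise.** If a matched server $s$ has $\operatorname{gap}(s)<w(s)$, increase $p(s)$ by one.

**Rezoning.** Whenever a price change makes $|p(s)-i(s)\Lambda|=\Lambda$, immediately set $i(s)=p(s)/\Lambda$ and replace $r(s)$ by $\min\{r(s)+1,R\}$.

An insertion starts when no rule applies. So along its path,
$$p(s_{t+1})=m(s_t)\le p(s_t)-w(s_t).\tag{1}$$
The path is therefore simple and ends at a free server.

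### 4.2 Invariants

The following statements hold before and after each application of a rule, and between requests.

**(I1)** Free servers have price $0$. Every server satisfies $\operatorname{gap}(s)\le K$, $\ |p(s)-i(s)\Lambda|<\Lambda$, and $p(s)\le K\Lambda+1$.

**(I2)** Each $F_{i,r}$ is a flat that contains all servers of type $(i,r)$. Moreover, $F_{i,r}\subseteq F_{i',r'}$ whenever $r'\ge r+|i-i'|$.

Since free servers have price $0$, we have $T(U_j)=L_j$. Hence
$$\sigma(U_j)=|L_j|.\tag{2}$$

We first derive a price bound from the invariants, and then verify the invariants by induction.

**Lemma 5.** If the invariants hold and none of rules 1–3 applies, then every price is at most $K\Lambda$.

*Proof.* Since rule 1 does not apply, $\rho(X)\ge\delta|X|$ for all $X$.

Let $Z$ be a set of servers in a single zone $i$, and let $Z_r$ be its part of class $r$. By (I2), $Z_0\cup\dots\cup Z_{r-1}\subseteq F_{i,r-1}$. Since rule 2 does not apply,
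$$\rho(Z)\ \ge\ \rho(Z_0)+\sum_{r=1}^R\rho(Z_r\mid F_{i,r-1})\ \ge\ \delta\,w(Z).\tag{3}$$

Fix an integer $a\ge1$, and let $W=\{s:a\le p(s)<a+\Delta+K\}$. By (I1) and $\Delta+K\le\Lambda$, the set $W$ meets at most three zones. Since $W\subseteq U_a$, inequality (3) gives $\delta\,w(W)\le3\rho(U_a)$.

For $a\le j<a+\Delta$, we have $L_j\subseteq W$, because gaps are at most $K$. By (2), $\rho(U_{a+\Delta})\le|L_j|$. At least half of $L_j$ is unstretched, and an unstretched server $s$ lies in at most $w(s)$ of the sets $L_j$. Summing over $j$ gives
$$\Delta\,\rho(U_{a+\Delta})\le2w(W)\le\frac6\delta\,\rho(U_a).$$
Thus $\rho(U_{a+\Delta})\le\rho(U_a)/2$.

Since $\rho(U_1)\le N<2^{K^3}$, the integer $\rho(U_{1+K^3\Delta})$ is zero. Nonempty sets have positive rank, so $U_{1+K^3\Delta}$ is empty. Finally, $K^3\Delta=K\Lambda$. ∎

*Verification of (I1).* The operations affect gaps as follows.

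* An import gives the new servers gap $0$ and changes no other gap.
* An augmentation sets the gaps on its path to $0$ and changes no other gap.
* An export decreases no remaining value $m(s)$.
* Lowering at $j$ applies the nondecreasing map $x\mapsto x-\mathbf 1[x\ge j]$ to all values of $p$, and hence to all values of $m$. Gaps fall by one on $L_j$ and are unchanged elsewhere.
* Raising $s$ decreases no value of $m$, and afterwards $\operatorname{gap}(s)\le w(s)$.

So gaps stay at most $K$. A matched server stays matched while it is in the layer, so free servers have price $0$. Prices change in steps of one, so rezoning maintains $|p(s)-i(s)\Lambda|<\Lambda$. A raise happens only when Lemma 5 applies. Hence prices never exceed $K\Lambda+1$, and zones never exceed $K$.

*Verification of (I2).* The inclusions are preserved because closure is monotone, and because the indices updated by rule 2 are upward closed in the order given in (I2).

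Demoted servers are added to the set of their new type. If rezoning gives a server the type $(i\pm1,r+1)$ with $r+1<R$, then it already lies in $F_{i,r}\subseteq F_{i\pm1,r+1}$.

It remains to check that an export preserves flatness. Let $Y=\operatorname{cl}(F\cup E)$, and let primes refer to the graph after the export. For $Z\supseteq E$, the set $C'(Z\setminus E)$ consists of the remaining clients of $C(Z)$. So for $Z\supsetneq Y$,
$$\sigma'(Z\setminus E)-\sigma'(Y\setminus E)\ \ge\ \sigma(Z)-\sigma(Y)>0 .$$
Thus $Y\setminus E$ is a flat. The same description of $C'$ shows that
$$T'(Y\setminus E)=T(Y)\setminus E.\tag{4}$$

### 4.3 Counting the rule applications

Fix any finite initial part of the execution, and define three quantities for it:

* $A$ is the number of rezonings.
* $D$ is the sum of $|X|$ over all demotions.
* $\mathcal L$ is the sum of $|L_j|$ over all lowerings.

**Lemma 6.** We have $A\le2KN$, $\ D\le3KN$ and $\mathcal L\le5K^2N$.

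*Proof.* Consider the *excess* $\sum_s\max\{0,\operatorname{gap}(s)-w(s)\}$. By the list of gap changes above, it increases only at demotions, and then by at most the weight removed.

Each server starts with weight $K$, and each rezoning adds at most $K$. So the total weight removed is at most $K(N+A)$. Lowering at $j$ reduces the excess by more than $|L_j|/2$. Therefore
$$\mathcal L\le2K(N+A).\tag{5}$$

At a lowering, rule 1 does not apply, so $|U_j|\le|L_j|/\delta$ by (2). The sum of all price decreases is thus at most $\mathcal L/\delta$. By (I1), the sum of all price increases is at most $N(K\Lambda+1)+\mathcal L/\delta$.

Each rezoning of a server requires its price to have moved by $\Lambda$ since its import or its previous rezoning. Hence
$$A\Lambda\le N(K\Lambda+1)+2\mathcal L/\delta .$$
Using (5) and $\delta\Lambda=12K^2$, we get
$$A\le N\Big(K+\frac1{48}\Big)+\frac{N+A}{3K}.$$
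Since $K\ge2$, this implies $A\le2KN$. Then (5) gives $\mathcal L\le5K^2N$.

Classes start at $R$ and increase only at rezonings, by at most one. So $D\le RN+A\le3KN$. ∎

These bounds limit the numbers of demotions and lowerings, and the proof also bounds the number of raises. There are at most $N$ exports. So stabilization always terminates, and the total number of rule applications is polynomial. Ranks, closures and the sets in rules 1 and 2 can be found in polynomial time by submodular minimization.

### 4.4 Counting the moves

The *type* of a move is the type of the server that the client leaves.

By (1) and Lemma 5, each insertion makes at most $\Lambda$ moves of class $R$. There are at most $K\delta N$ insertions, so there are at most $K\delta N\Lambda=12K^3N$ moves of class $R$.

For the other classes we use the sets $F$. Such a set grows only by *enlargements* $F\to\operatorname{cl}(F\cup X)$. Here $X$ is an exported set, a demoted set, or the empty set (for the closure after a request).

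Just before every enlargement, $F$ is exact:

* In rules 1 and 2, it is a flat.
* An insertion decreases each surplus by $0$ or $1$, so a flat remains exact.
* After an import of $E$, the surplus of sets of old servers is unchanged. Also $\sigma(Z)\ge\sigma(Z\setminus E)$ for all $Z$, because old clients have no neighbour in $E$ and new clients are matched into $E$. So a flat remains exact.

An enlargement therefore increases $\sigma(F)$ by exactly $\rho(X\mid F)$. Let $G_{i,r}$ be the sum of these increases over all enlargements of $F_{i,r}$.

**Lemma 7.** For $r<R$, the number of moves of type $(i,r)$ is at most
$$2^{-r}\,(3\Lambda G_{i,r}+KN+\mathcal L).$$

*Proof.* Write $F=F_{i,r}$, and put
$$g(x)=\min\{3\Lambda,\ \max\{0,(i+1)\Lambda-x\}\}.$$
This function is nonincreasing and $1$-Lipschitz. It has slope $-1$ on $[(i-2)\Lambda,(i+1)\Lambda]$. Define the potential
$$\Phi=\sum_{s\in T(F)}g(m(s))=\sum_{s\in F}g(m(s))-\sum_{c\in C(F)}g(m(c)).$$
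It is nonnegative and initially zero. We consider each way it can change.

*Augmentation.* No value $m(c)$ of an old client changes. If the new client joins $C(F)$, its term can only decrease $\Phi$.

For each move from $s_t$ to $s_{t+1}$, the value $m(s_t)$ rises from $p(s_{t+1})$ to $p(s_t)$. No other value $m(s)$ changes. If the move has type $(i,r)$, then $s_t\in F$ by (I2). By (I1), $g$ has slope $-1$ on $[p(s_t)-2^r,p(s_t)]$. So by (1), each move of type $(i,r)$ decreases $\Phi$ by at least $2^r$, and no move increases it.

*Lowering at $j$.* The value $m(s)$ falls by one if $m(s)\ge j$, and is otherwise unchanged. The affected servers lie in $U_j$. By Lemma 3(a) and (2), $\Phi$ increases by at most $|T(F)\cap U_j|\le|L_j|$.

*Enlargement from $F$ to $F'$.* Let $Q=C(F')\setminus C(F)$. By Lemma 3(b), there is a matching $\pi$ of $Q$ into $F'\setminus F$. For $c\in Q$, we have $g(m(c))\ge g(p(\pi(c)))$. For every server, $g(m(s))\le g(p(s))+K$, because gaps are at most $K$. So $\Phi$ increases by at most
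$$K|F'\setminus F|+\sum_{s\in(F'\setminus F)\setminus\pi(Q)}g(p(s))
\ \le\ K|F'\setminus F|+3\Lambda\big(\sigma(F')-\sigma(F)\big).$$
A server leaves $F$ only when it is exported. So the terms $|F'\setminus F|$ sum to at most $N$.

*All other steps.* Adding imported vertices and changing types do not affect $\Phi$. A raise decreases no value of $m$, so it does not increase $\Phi$. By (4), deleting an exported set only removes terms from the sum over $T(F)$, and it decreases no remaining value of $m$.

The total increase of $\Phi$ is thus at most $3\Lambda G_{i,r}+KN+\mathcal L$. This also bounds its total decrease. ∎

**Lemma 8.** $\displaystyle\sum_{i,r}2^{-r}G_{i,r}\le39K\delta N$.

*Proof.* Closures after requests contribute nothing.

Consider a demotion of $X$ from type $(i,r)$. By (I2), every set that it enlarges contains $F_{i,r-1}$. So each increase is at most $\rho(X\mid F_{i,r-1})<\delta2^r|X|$. The contribution of this demotion is at most
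$$\delta2^r|X|\sum_{d\in\mathbb Z}\ \sum_{r'\ge r-1+|d|}2^{-r'}=12\,\delta|X|.$$
All demotions together contribute at most $12\delta D\le36K\delta N$.

For an export of $E$, each increase is at most $\rho(E)\le\sigma(E)<\delta|E|$. Since $\sum_{i,r}2^{-r}\le2(K+1)\le3K$, all exports together contribute at most $3K\delta N$. ∎

By Lemmas 6–8, the number of moves of class below $R$ is at most
$$3\Lambda\cdot39K\delta N+3K\,(KN+5K^2N)=O(K^3N),$$
where we used $\delta\Lambda=12K^2$. This proves Proposition 4 and completes the proof of Theorem 1. ∎

## 5. The lower bound: proof of Theorem 2

We construct the instance while observing the algorithm. Since the algorithm is deterministic, this defines a fixed instance. We first allow large client degrees, and reduce them to three in Section 5.4.

Let $h$ be the largest integer with $2(6h^2)^{3h+2}\le n$, and put $b=6h^2$. Then $h=\Theta(\log n/\log\log n)$.

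### 5.1 Rods

A *rod* of length $\ell\ge2$ consists of servers $v_1,\dots,v_\ell$ and $\ell-1$ clients called *links*. Link $i$ is adjacent to exactly $v_i$ and $v_{i+1}$. We call $v_1$ *end $0$* and $v_\ell$ *end $1$*.

Consider a matching that covers all links. If some other client occupies end $0$, then link $i$ is matched to $v_{i+1}$ for every $i$. If some other client occupies end $1$, then link $i$ is matched to $v_i$ for every $i$. So passing from one of these situations to the other reassigns every link.

To *weld* $b$ rods of length $\ell$, insert $b-1$ links that join them into one rod of length $b\ell$.

### 5.2 The recursive procedure

For $0\le j\le h$, the procedure $\mathrm{Run}_j(\mathcal A)$ takes a set $\mathcal A$ of $b^{j+1}$ rods of equal length.

If $j=0$, it welds the $b$ rods. If $j\ge1$, it does the following.

1. Insert $2b^j$ clients, called the *probes* of this call. Each is adjacent to end $j\bmod2$ of every rod in $\mathcal A$.
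2. Repeat $b-2$ times: select a set $\mathcal B$ of $b^j$ rods of $\mathcal A$ that this call has not selected before and that currently hold probes of this call. Then execute $\mathrm{Run}_{j-1}(\mathcal B)$.
3. Discard the $2b^j$ rods that were never selected. No later client will be adjacent to them.

A completed call $\mathrm{Run}_j$ produces $(b-2)^j$ welded rods.

**Lemma 9.** At all times all clients can be matched, and the selection in step 2 is always possible. This remains true when welded rods from earlier top-level calls are used as input.

*Proof.* Consider any moment of the construction. Each call with $j\ge1$ that has begun has at least $b^{j+1}-(b-2)b^j=2b^j$ rods that it has not selected. These rods have not been passed to a subcall or welded since the call began, and they are distinct for distinct calls.

Assign the probes of each call to the appropriate ends of distinct such rods. Every rod then holds at most one probe, and its links can be matched to its other servers. So all clients can be matched, and the algorithm's maximum matching covers them all.

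For a completed call on $\mathcal B$, define its *room* as the number of servers in $\mathcal B$, minus the number of original links of $\mathcal B$, minus the number of clients inserted during the call and its subcalls. All the subtracted clients have all their neighbours in $\mathcal B$. So the room bounds the number of other clients that can be matched into $\mathcal B$.

A call $\mathrm{Run}_0$ has room $1$. In a call $\mathrm{Run}_j$ with $j\ge1$, the $2b^j$ probes cancel the $2b^j$ unselected rods. By induction, the room of $\mathrm{Run}_j$ is $(b-2)^j$.

Now consider a selection in a call $\mathrm{Run}_j$. Its completed subcalls have total room at most $(b-2)^j\le b^j$. So at least $b^j$ of its $2b^j$ probes occupy rods that it has not yet selected. These rods are distinct, because the probes are adjacent to only one server of each rod. ∎

**Lemma 10.** Suppose that a rod reaches a call $\mathrm{Run}_0$ during a call $\mathrm{Run}_h$. Then each of its links is reassigned at least $h-1$ times during that call $\mathrm{Run}_h$.

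*Proof.* The rod is selected successively by calls with $j=h,h-1,\dots,1$. When the call with index $j$ selects it, a probe occupies its end $j\bmod2$. So every link is reassigned between any two consecutive selections. ∎

### 5.3 The instance

Let $n_0$ be the largest multiple of $b^{3h+2}$ that is at most $n/2$. Then $n_0\ge n/4$. Insert links that arrange $n_0$ servers into rods of length $b^{h+1}$. The other servers are *spare*.

Perform phases $t=1,\dots,h$. In phase $t$, the available rods have length $b^{h+t}$. Divide them into batches of $b^{h+1}$ rods, discard any incomplete batch, and execute $\mathrm{Run}_h$ on each full batch. The welded rods are available for the next phase.

An incomplete batch contains fewer than $b^{2h+1+t}\le n_0/b$ servers. In a full batch, the fraction of servers discarded is $1-(1-2/b)^h\le2h/b$. So the number of servers discarded in all phases is at most
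$$h\,(2h+1)\,n_0/b\le n_0/2 .$$

In every phase, the rods that reach $\mathrm{Run}_0$ therefore contain at least $n_0/2$ servers, and hence at least $n_0/4$ links. By Lemma 10, the total recourse is at least
$$h(h-1)\,\frac{n_0}{4}=\Omega\!\left(\frac{n\log^2n}{(\log\log n)^2}\right).$$

### 5.4 Degree three

Replace a probe with neighbours $u_1,\dots,u_d$ by clients $y_1,\dots,y_d$, using $d-1$ fresh spare servers $z_1,\dots,z_{d-1}$. Make $y_i$ adjacent to $u_i$, and to $z_{i-1}$ and $z_i$ when they exist.

In any matching that covers these $d$ clients, some $y_i$ is matched to $u_i$. Regard the first such $u_i$ as the server occupied by the probe. Conversely, for each $i$, the $d$ clients can be matched into $\{u_i,z_1,\dots,z_{d-1}\}$. So Lemmas 9 and 10 hold unchanged.

One batch uses at most
$$\sum_{j=1}^h b^{h-j}\cdot2b^j\cdot b^{j+1}\le4b^{2h+1}$$
spare servers, and phase $t$ has at most $n_0/b^{2h+1+t}$ batches. The whole construction thus uses at most $4n_0\sum_{t\ge1}b^{-t}\le n_0$ spare servers, and that many are available.

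All clients are matched, so there are at most $n$ of them. This proves Theorem 2. ∎

## 6. Open problems

The optimal deterministic recourse is $n\log^2n/(\log\log n)^{\Theta(1)}$, with the exponent between $1$ and $2$. The exact exponent remains open. It also remains open whether SAP itself has recourse $o(n\log^2 n)$, and whether a randomized algorithm can achieve $O(n\log n)$ against an oblivious adversary.

## References

1. Y. Azar, J. Naor and R. Rom. The competitiveness of on-line assignments. *Journal of Algorithms*, 1995.
2. J. Baligács, B. Bosek, P. Putra, M. Sokołowski and A. Zych-Pawlewicz. A tight lower bound for malicious online bipartite matching with limited recourse budget. arXiv:2608.22524, 2026.
3. A. Bernstein, J. Blikstad, T. Saranurak and T.-W. Tu. Maximum flow by augmenting paths in $n^{2+o(1)}$ time. *FOCS*, 2024.
4. A. Bernstein, J. Holm and E. Rotenberg. Online bipartite matching with amortized $O(\log^2 n)$ replacements. *Journal of the ACM*, 2019. arXiv:1707.06063.
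5. D. P. Bertsekas. The auction algorithm: a distributed relaxation method for the assignment problem. *Annals of Operations Research*, 1988.
6. B. Bosek, D. Leniowski, P. Sankowski and A. Zych. Online bipartite matching in offline time. *FOCS*, 2014.
7. B. Bosek, D. Leniowski, P. Sankowski and A. Zych-Pawlewicz. A tight bound for shortest augmenting paths on trees. *Theoretical Computer Science*, 2022.
8. N. Buchbinder, A. Gupta, D. Hathcock, A. R. Karlin and S. Sarkar. Maintaining matroid intersections online. *SODA*, 2024. arXiv:2309.10214.
9. K. Chaudhuri, C. Daskalakis, R. D. Kleinberg and H. Lin. Online bipartite perfect matching with augmentations. *INFOCOM*, 2009.
10. A. V. Goldberg and R. E. Tarjan. A new approach to the maximum-flow problem. *Journal of the ACM*, 1988.
11. E. F. Grove, M.-Y. Kao, P. Krishnan and J. S. Vitter. Online perfect matching and mobile computing. *WADS*, 1995.
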